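# Local Certificates and the Limits of the Flag Algebra Hierarchy for Turán Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when the semidefinite hierarchy of the flag algebra method is exact at a finite level. We prove that no level establishes Turán's conjecture on complete 3-graphs: for every $t\ge4$, the level-$N$ bound on the Turán density of $K_t^3$ exceeds $1-4/(t-1)^2$ by at least $c_tN^{-24}$. In particular, the value $5/9$ for the tetrahedron is never reached. Nor does any level reach the density of an iterated construction, such as the conjectured value $2/7$ for $K_4^-$. In the other direction, the hierarchy is exact at a finite level for every perfectly stable problem whose optimal blow-up is unique and satisfies a second-order condition. This includes the Fano plane. Our approach adapts a local certificate at Karush–Kuhn–Tucker (KKT) points from nonconvex quadratic programming.

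## 1. Introduction

Let $\mathcal G$ be a class of $r$-uniform hypergraphs, called graphs below, that is closed under taking induced subgraphs. Let $f$ be a linear combination of subgraph densities. We study the extremal problem
$$
\lambda^*=\lim_{n\to\infty}\lambda(n),\qquad \lambda(n)=\max\{f(G):G\in\mathcal G,\ |V(G)|=n\}. \tag{1}
$$
When $\mathcal G$ is the class of $\mathcal F$-free graphs and $f$ is the edge density, $\lambda^*$ is the Turán density of $\mathcal F$. Turán's conjecture, which dates from 1941, states that for the complete 3-graph $K_t^3$ this density is
$$
\pi_t:=1-\frac{4}{(t-1)^2}.
$$
See [12] for a survey.

Razborov's semidefinite method [19, 20] produces upper bounds $\lambda_N$ that decrease to $\lambda^*$. For many problems a small level $N$ is already exact. For the tetrahedron $K_4^3$, level 6 gives $0.561666$, against $\pi_4=5/9$ [2, 20], and a larger computation gives $0.5615$ [1]. Would a sufficiently large computation close the gap? More generally, which problems can the method solve exactly? We answer the first question, and we answer the second for two broad classes of problems.

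### 1.1. A Local Certificate Framework

Qu, Sun and Xu [18] consider a nondegenerate KKT point of a nonconvex quadratic program at which the Hessian is positive definite on the active face. They write the objective, minus its value at that point, as a sum of three terms:

- a positive semidefinite form;
- a nonnegative combination of products of slacks;
- the product of the gradient term with the slack of a cut.

Directions along the face are handled by a Schur complement, and directions leaving the face by the positive multipliers. The cut limits the region in which this decomposition has to work.

We carry this idea over to (1). The active face becomes the family of blow-ups of the optimal pattern, and the slacks become densities of misplaced edges. Positivity of the multipliers becomes perfect stability. We use the correspondence in two ways.

**(a) Constructing a certificate.** At a nondegenerate optimum, we represent the objective on the face by squares and multiply these squares by a cut. We then show that the remainder is nonnegative.

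**(b) Excluding a certificate.** At a degenerate optimum, we separate the gradient term from each square of a supposed certificate and bound the resulting Schur complement. The bound is too small to account for the gradient of the objective.

### 1.2. Main Contributions

Theorem 1 shows that $\lambda_N\ge\pi_t+c_tN^{-24}$ for $K_t^3$, for all $t\ge4$ and all $N$. This holds whether or not Turán's conjecture is true.

Theorem 2 shows that in a Turán problem every $\lambda_N$ is strictly larger than the density of any admissible iterated construction.

Theorem 3 treats perfectly stable problems with a unique interior optimum. It shows that some level is exact if and only if one polynomial on a simplex has a sum-of-squares certificate. The usual second-order condition is sufficient for this.

The negative results concern the standard hierarchy defined in Section 2.2. They do not decide Turán's conjecture, and they do not exclude proofs that combine flag algebras with induction or with assumptions on degrees.

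### 1.3. Related Work

Hatami and Norine [11] proved that the method is not complete, and that the validity of linear inequalities between graph densities is undecidable. Blekherman, Raymond, Singh and Thomas [3] found simple inequalities with no sum-of-squares proof, using terms of lowest degree. Falgas-Ravry and Vaughan [8] discuss which Turán problems may be beyond the method. Failure for the tetrahedron and for iterated constructions has been widely expected, but to our knowledge it had not been proved.

The switch of links in Section 3 is of the kind used in the constructions of Brown [5] and Kostochka [13]. Markov's inequality was used to obtain degree lower bounds by Stengle [23].

Pikhurko, Sliačan and Tyros [17] defined perfect stability and deduced it from flag algebra certificates. Theorem 3 goes in the opposite direction. Its finite-dimensional counterparts are due to Scheiderer [21], Marshall [14] and Nie [16]. The last step of its proof resembles Pólya's theorem with zeros [6].

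### 1.4. Organization

Section 2 defines the hierarchy and perfect stability. Section 3 treats Turán's conjecture, Section 4 iterated constructions, and Section 5 finite convergence. Section 6 concludes. The one long proof is given in Appendix A.

## 2. Preliminaries

### 2.1. Notations

We write $[m]=\{1,\dots,m\}$, and $\mathcal G_n$ for the $n$-vertex graphs in $\mathcal G$. Members of $\mathcal G$ are called *admissible*.

A *statistic* of order $k$ is a real function $g$ on admissible graphs with vertex set $[k]$. For $G\in\mathcal G_n$ with $n\ge k$, the value $g(G)$ is the mean of $g$ over all $k$-tuples of distinct vertices of $G$. The product of two statistics is defined by evaluating the factors on disjoint tuples. The objective $f$ is a statistic.

A *model* $W$ is a probability space with a symmetric measurable rule that decides whether $r$ points form an edge. An *$N$-sample* is the graph on $N$ independent points, and $g(W)$ is the expectation of $g$ on a sample. The model is admissible if its samples are almost surely admissible.

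### 2.2. The Hierarchy

A *square of level $N$* is a statistic of the form
$$
q(R,U)\,q(R,U').
$$
Here $R,U,U'$ are disjoint tuples with $|U|=|U'|$ and $|R|+2|U|\le N$, and $q$ is any real function of the labelled graph induced on $(R,U)$. The entries of $R$ are the *roots*.

Let $\mathcal C_N$ be the set of statistics that agree on $\mathcal G_N$ with a finite sum of squares of level $N$. Define
$$
\lambda_N=\inf\{\lambda:\lambda-f\in\mathcal C_N\}.
$$
This is the usual flag algebra program on $N$ vertices, with all types and all flags.

Taking $U$ empty shows that $\mathcal C_N$ contains every statistic of order at most $N$ that is nonnegative on $\mathcal G_N$. A square multiplied by a nonnegative function of the roots and of further vertices is again a square, with more roots.

On an admissible model, the value of a square is
$$
\mathbb E_R\big[Q(R)^2\big],\qquad Q(R)=\mathbb E_U\,q(R,U). \tag{2}
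$$
On a graph with $n$ vertices, its value is at least $-O(1/n)$. Consequently $\lambda^*\le\lambda_N\le\lambda(N)$.

### 2.3. Blow-ups and Perfect Stability

A *pattern* $B$ is a set of $r$-multisets on $[m]$. A *blow-up* of $B$ is a graph with a part map $\varphi:V\to[m]$ such that an $r$-set is an edge exactly when its image lies in $B$.

The pattern is *reduced* if for all $i\ne j$ there is an $(r-1)$-multiset $S$ such that exactly one of $S+i$ and $S+j$ lies in $B$. Any pattern can be reduced by merging parts.

Let $\Delta=\{x\in\mathbb R^m_+:\sum x_i=1\}$. For a statistic $g$, let $\hat g(x)$ be its value on the blow-up model with part weights $x\in\Delta$. This is a polynomial, and $\widehat{gh}=\hat g\hat h$. A finite blow-up $G'$ with $n$ vertices and part ratios $x$ satisfies $g(G')=\hat g(x)+O(1/n)$.

Let $\operatorname{dist}(G)$ be the least number of $r$-sets that must be changed to turn $G$ into a blow-up of $B$, divided by $n^r$.

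**Definition 1** ([17], stated there for $r=2$). Problem (1) is *perfectly $B$-stable* if there is a constant $C$ such that
$$
\operatorname{dist}(G)\le C\big(\lambda(n)-f(G)\big)\quad\text{for all } n\ge C \text{ and } G\in\mathcal G_n .
$$

### 2.4. Polynomials on the Simplex

Let $T$ be the set of polynomials that agree on $\Delta$ with a finite sum of terms $x^\beta q(x)^2$. This set is closed under sums and products. We use four known facts.

**(P1)** A polynomial that is positive on $\Delta$ lies in $T$ (Pólya; see [14]).

**(P2)** If a polynomial $z$ vanishes on $\{x\in\Delta:P(x)\le0\}$, then $Pt_2=z^{2j}+t_1$ for some $j\ge1$ and $t_1,t_2\in T$ (Krivine and Stengle; see [14]).

**(P3)** Let $P\ge0$ on $\Delta$. Then $P\in T$ if all its zeros are in the relative interior and its Hessian along $\Delta$ is positive definite at each of them [14, 21]. Also $P\in T$ whenever $m\le3$ [22].

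**(P4)** A polynomial $p$ of degree at most $N$ satisfies $\max|p'|\le(2N^2/L)\max|p|$ on any interval of length $L$ (Markov). Applying linear functionals extends this to polynomials with values in a Euclidean space.

## 3. A Lower Bound for Turán's Problem

Throughout this section $r=3$, $t\ge4$, $\mathcal G$ is the class of $K_t^3$-free graphs, and $f$ is the edge density.

### 3.1. A Two-Parameter Family

Let $t_0\in\{4,5\}$ have the same parity as $t$. We first define a *core* with no clique on $t_0$ points.

- For $t_0=4$, the core has parts $V_0,V_1,V_2$. Its edges are the transversal triples and the triples with two points in $V_i$ and one in $V_{i+1}$, with indices modulo 3.
- For $t_0=5$, the core has parts $V_0,V_1$. Its edges are the triples that meet both parts.

Give the core total weight $(t_0-1)/(t-1)$, divided equally among its parts, and let $p$ be the weight of one core part. Add $(t-t_0)/2$ further parts, each of weight $2/(t-1)$. A triple that is not contained in the core is an edge unless it lies inside one further part.

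The core has density $\pi_{t_0}$. The non-edges of the whole model therefore have density
$$
\frac{4(t_0-1)+4(t-t_0)}{(t-1)^3}=1-\pi_t .
$$

For $x,y\in[0,1]$, choose $X\subset V_1$ and $Y\subset V_0$ of relative measures $x$ and $y$. The model $W_{x,y}$ is obtained by two changes:

1. A core triple with two points in $X$ and third point $z$ is an edge if and only if $z\in(V_1\setminus X)\cup Y$.
2. A triple with two points in $Y$ and one in $X$ is a non-edge.

**Lemma 1.** *The model $W_{x,y}$ is admissible, and with $\gamma=3p^3$,*
$$
f(W_{x,y})=\pi_t-\gamma\,x(x^2-xy+y^2).
$$

*Proof.* A clique has at most two points in each further part. It therefore suffices to show that it has at most $t_0-1$ points in the core. If it has at most one point in $X$, its core points form a clique of the original core, and we are done.

Suppose it has two points $v,v'\in X$. By change 1, its other core points lie in $(V_1\setminus X)\cup Y$. At most one lies in $V_1\setminus X$, since $v$ and two such points form a non-edge. At most one lies in $Y$, by change 2. This settles $t_0=5$. For $t_0=4$, a point of $V_1\setminus X$ and a point of $Y$ form a non-edge with $v$, so the clique has at most three core points.

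In the original core, the link of a pair in $V_1$ is a single part, of weight $p$. Change 1 replaces it by a set of weight $p(1-x)+py$, which adds $3p^3x^2(y-x)$ to the density. Change 2 subtracts $3p^3xy^2$. ∎

The loss $x(x^2-xy+y^2)$ is $x$ times a sum of squares of linear forms. The flag algebra cannot use this representation, because a single point of $Y$ has no effect on a sample unless two points of $X$ are present.

### 3.2. Restriction of a Certificate to the Family

**Lemma 2.** *Let $\lambda\le1$ and $\lambda-f\in\mathcal C_N$. Then on $[0,1]^2$,*
$$
\lambda-\pi_t+\gamma x(x^2-xy+y^2)=\sum_\nu v_\nu(x)\,y^{b_\nu}(1-y)^{b'_\nu}\,Q_\nu(x,y)^2, \tag{3}
$$
*where each term is a polynomial of degree at most $N$, and $v_\nu\ge0$ on $[0,1]$. Moreover, the polynomial*
$$
D(x)=\sum_{\nu:\,b_\nu=0}v_\nu(x)\,\big(\partial_yQ_\nu(x,0)\big)^2
$$
*satisfies $D(x)\le128N^8x^2$ on $[0,1]$.*

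*Proof.* Evaluate the certificate on $W_{x,y}$ using (2). Split the expectation over $R$ according to the cell of each root, where the cells are $X$, $V_1\setminus X$, $Y$, $V_0\setminus Y$ and the remaining parts. This gives (3), with
$$
v_\nu=c_\nu x^{a_\nu}(1-x)^{a'_\nu},\qquad c_\nu\ge0 .
$$
Here $a_\nu$ and $b_\nu$ count the roots in $X$ and in $Y$.

*Divisibility.* Let $b_\nu=0$. The derivative $\partial_yQ_\nu(x,0)$ is a sum over the points of $U$. Each summand is a constant times the expected change in $q$ when that point moves from $V_0\setminus Y$ to $Y$, all other points being outside $Y$. The move changes the graph only if $(R,U)$ contains at least two points of $X$.

Hence for $a_\nu<2$ the derivative is divisible by $x^{2-a_\nu}$, and the corresponding term of $D$ is divisible by $x^{4-a_\nu}$. For $a_\nu\ge2$, the factor $v_\nu$ is divisible by $x^2$. Thus $x^2$ divides $D$.

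*Size.* Fix $x\in[0,1]$. For the indices with $b_\nu=0$, set
$$
S_\nu(y)=\sqrt{v_\nu(x)}\,(1-y)^{\lfloor b'_\nu/2\rfloor}Q_\nu(x,y).
$$
The left side of (3) equals $\lambda-f(W_{x,y})\le1$. So the vector $S=(S_\nu)$ satisfies $\|S(y)\|^2\le2$ on $[0,1/2]$. By (P4), $\|S'(0)\|\le4\sqrt2N^2$. Since
$$
\sqrt{v_\nu(x)}\,\partial_yQ_\nu(x,0)=S'_\nu(0)+\lfloor b'_\nu/2\rfloor S_\nu(0),
$$
we obtain $\sqrt{D(x)}\le4\sqrt2N^2+\sqrt2N\le8N^2$.

The degree of $D$ is at most $N$, so two applications of (P4) give $|D''|\le256N^8$ on $[0,1]$. Since $D(0)=D'(0)=0$, the bound follows. ∎

### 3.3. The Gap at Level N

**Theorem 1.** *For all $t\ge4$ and $N\ge3$, the level-$N$ bound on the Turán density of $K_t^3$ satisfies*
$$
\lambda_N\ \ge\ 1-\frac4{(t-1)^2}+\frac{\gamma^4}{2^{34}N^{24}},\qquad\text{where }\gamma\ge\frac3{(t-1)^3}.
$$

*Proof.* Since $1-f\in\mathcal C_N$, it suffices to consider $\lambda\le1$ with $\lambda-f\in\mathcal C_N$. Put
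$$
x=\frac{\gamma}{2048N^8},\qquad y_0=2x,
$$
so that $Ny_0\le1/2$. Apply to both sides of (3) the linear functional
$$
F\longmapsto F(x,0)+y_0\,\partial_yF(x,0).
$$
The left side becomes $\lambda-\pi_t-\gamma x^3$.

On the right side, a term with $b_\nu\ge1$ gives a nonnegative number. A term with $b_\nu=0$ gives
$$
v_\nu\big[(1-b'_\nu y_0)Q_\nu^2+2y_0Q_\nu\,\partial_yQ_\nu\big]\ \ge\ -2y_0^2\,v_\nu\,(\partial_yQ_\nu)^2,
$$
with everything evaluated at $(x,0)$. The inequality follows from $1-b'_\nu y_0\ge1/2$ by minimizing over the value of $Q_\nu$. This is the Schur complement step.

Summing over $\nu$ and using Lemma 2,
$$
\lambda-\pi_t\ \ge\ \gamma x^3-2y_0^2D(x)\ \ge\ \gamma x^3-1024N^8x^4=\tfrac12\gamma x^3 .
$$
This is the stated bound. ∎

**Remark 1.** Take $t=4$ and $y=2x$, and omit change 2. The resulting model has edge density $5/9+x^3/9$. Its only tetrahedra have two points in $X$ and two in $Y$, so their density is $O(x^4)$. Thus no finite multiple of the tetrahedron density bounds the excess over $5/9$. In optimization terms, the constraint has no Lagrange multiplier. The next section turns this observation into a general test.

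## 4. Iterated Constructions

In this section $\mathcal G$ is the class of $\mathcal F$-free $r$-graphs for an arbitrary family $\mathcal F$, and $f$ is the edge density.

### 4.1. A Necessary Condition for Exactness

Let $\mathcal G'\subset\mathcal G$ consist of the graphs that remain $\mathcal F$-free when their vertices are replaced by arbitrary sets of twins. Here no edge contains two twins of the same vertex. The class $\mathcal G'$ is closed under this operation and under taking subgraphs.

**Lemma 3.** *Suppose $\lambda_N\le\Lambda<1$. There is a constant $C$ such that every model $W$, admissible or not, satisfies*
$$
f(W)\le\Lambda+C\,\Pr\big(\text{the $N$-sample of $W$ is not in }\mathcal G'\big).
$$

*Proof.* Let $\Lambda<\lambda\le1$, and write $\lambda-f$ as a sum of squares on $\mathcal G'_N$. We may take each $q$ symmetric in $U$ and zero outside $\mathcal G'$.

Consider the following random model $\omega$. Choose uniformly a graph $H\in\mathcal G'$ with between $1$ and $N$ vertices. Choose vertex weights uniformly from the simplex, and replace each vertex by a set of twins of that weight.

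For fixed $|R|$ and $|U|$, the expected value of a square under $\omega$ is a positive definite quadratic form in $q$. Indeed, suppose it vanishes, and take any labelled $H\in\mathcal G'$ on $|R|+|U|$ vertices. Place the roots at the first $|R|$ vertices. By (2), $Q(R)$ vanishes identically as a homogeneous polynomial in the weights. Its coefficient at the product of the weights of the other vertices is $|U|!\,q(H)$, so $q(H)=0$.

The squares have total value at most $1$ under $\omega$. Hence $\sum\|q\|_\infty^2$ is bounded independently of $\lambda$.

The two sides of the certificate thus agree on $\mathcal G'_N$, and they differ by at most a constant $C$ on every other $N$-vertex graph. Squares are nonnegative on every model, by (2). Taking expectations in $W$ and letting $\lambda\downarrow\Lambda$ proves the claim. ∎

### 4.2. The Hierarchy Is Never Exact

Let $B$ be a pattern, and let $I\subset[m]$ be a set of *recursive* parts. Let $a\in\Delta$ satisfy $0<a_{i_0}<1$ for some $i_0\in I$.

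The *iterated model* has as its points the sequences with independent entries of law $a$. Given $r$ points, take the first coordinate at which their entries are not all equal to the same element of $I$. The points form an edge if the multiset of entries at that coordinate belongs to $B$.

**Theorem 2.** *If an iterated model is $\mathcal F$-free and has edge density $\Lambda\in(0,1)$, then $\lambda_N>\Lambda$ for every $N$.*

*Proof.* Let $H$ be a graph that occurs as a sample with positive probability. Its edges are determined by finite prefixes of the sampled points. With positive probability, any prescribed number of further points share those prefixes. Hence $H\in\mathcal G'$.

Let $Z$ be the set of sequences whose first $j$ entries equal $i_0$. It has measure $\varepsilon=a_{i_0}^j$. Let $W$ be the model obtained by making every $r$-set inside $Z$ an edge. Then
$$
f(W)=\Lambda+(1-\Lambda)\varepsilon^r .
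$$

The status of an $r$-set not contained in $Z$ does not depend on where in $Z$ its points lie. Also, $r$ points of $Z$ form an edge of the original model with probability $\Lambda>0$. So a sample of $W$ with at most $r$ points in $Z$ is almost surely a graph that has positive probability in the original model.

The $N$-sample of $W$ is therefore outside $\mathcal G'$ with probability $O(\varepsilon^{r+1})$. If $\lambda_N\le\Lambda$, this contradicts Lemma 3 for large $j$. ∎

**Remark 2.** The $K_4^-$-free construction of Frankl and Füredi [9] is an iterated model of density $2/7$, so $\lambda_N>2/7$ for all $N$. The iterated blow-up of one triple avoids the tight 5-cycle minus an edge [15] and has density $1/4$. This is the true Turán density [4], so for that problem the hierarchy converges to $1/4$ without reaching it.

## 5. Finite Convergence at a Nondegenerate Optimum

We return to general $\mathcal G$ and $f$, and make the following assumption.

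**(H)** The pattern $B$ is reduced, all its blow-ups are admissible, and (1) is perfectly $B$-stable. The maximizers of $\hat f$ on $\Delta$ have positive coordinates and form a single orbit under $\operatorname{Aut}(B)$.

Under (H), all large extremal graphs are blow-ups, so $\lambda^*=\max_\Delta\hat f$. Put $P=\lambda^*-\hat f$.

**Theorem 3.** *Under (H), the following are equivalent:*

*(a) $\lambda_N=\lambda^*$ for some $N$;*

*(b) $\lambda^*-f\in\mathcal C_N$ for some $N$;*

*(c) $P\in T$.*

*They hold if the Hessian of $\hat f$ along $\Delta$ is negative definite at a maximizer. They also hold if $m\le3$.*

The proof is in Appendix A.

**Remark 3.** Condition (c) is not automatic. Let $B$ be a 2-graph on $m\ge6$ vertices with no nontrivial automorphism, and let $\mathcal G$ be the class of its blow-ups. Perfect stability is then trivial. Fix $a$ in the relative interior of $\Delta$ and a positive definite sextic form $M$ on $\{\sum x_i=0\}$ that is not a sum of squares.

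With the polynomial $\mu$ and the lifting of Section A.2, there is a statistic $f$ with
$$
-\hat f=\mu(x)M(x-a)+\big(1-\mu(x)/\mu(a)\big)^8 .
$$
Then (H) holds. The lowest-order term of $P$ at $a$ is $\mu(a)M$, which is not a sum of squares, so $P\notin T$.

**Corollary 1.** *For the Fano plane, $3/4-f\in\mathcal C_N$ for some $N$.*

*Proof.* Take $B=\{112,122\}$, for which $\hat f=3x_1x_2$. By Theorem 3, it suffices to check perfect stability.

The Turán density is $3/4$ [7]. By [10], there is $\kappa>0$ such that every large Fano-free 3-graph on $n$ vertices with minimum degree above $(3/4-\kappa)\binom n2$ is bipartite.

Let $b(n)$ be the largest size of a blow-up of $B$ on $n$ vertices. Call $b(|V(G)|)-|E(G)|$ the *deficit* of $G$. Starting from $G\in\mathcal G_n$, repeatedly delete a vertex that violates the degree condition, for as long as more than $n/2$ vertices remain. Since $b(n)-b(n-1)=(3/4+o(1))\binom n2$, each deletion lowers the deficit by at least $cn^2$, for some $c>0$.

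If the process reaches $n/2$ vertices, the final deficit is at least $-o(n^3)$. The deficit of $G$ is then at least $cn^3/3$, while $\operatorname{dist}(G)\le1$.

Otherwise the process stops after $j$ deletions at a bipartite graph $H$. Then $G$ becomes a blow-up after at most $jn^2+\operatorname{deficit}(H)$ changes.

In both cases $n^3\operatorname{dist}(G)=O(\operatorname{deficit}(G))$, as required. ∎

## 6. Conclusion

For the problems treated here, exactness of the flag algebra hierarchy is decided by local behaviour near an optimal construction. Perfect stability and a second-order condition at a unique optimum give an exact certificate at a finite level. At Turán's constructions and at iterated constructions, a Lagrange multiplier fails to exist, and no level is exact.

Several questions remain. We have not optimized the exponent 24 in Theorem 1, and our proof of Theorem 3 gives no useful bound on $N$. It would also be interesting to know whether Theorem 1 survives when the hierarchy is strengthened by the assumption that all degrees are equal.

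## Appendix A. Proof of Theorem 3

Assume (H). Let $G$ be a graph and $G'$ a blow-up on the same $n$ vertices. An $r$-set is *wrong* if it is an edge of exactly one of them. Let $d$ be the number of wrong sets divided by $n^r$. A random tuple of bounded length contains a wrong set with probability $O(d)$, and it contains two disjoint wrong sets with probability $O(d^2)$.

We call $G'$ *$\delta$-balanced* if its vector of part ratios is within $\delta$ of a maximizer of $\hat f$.

Let $u_k(G)$ be the fraction of $k$-subsets of $G$ that do not induce a blow-up. It is nondecreasing in $k$, and $u_k(G)=O(\operatorname{dist}(G))$ for fixed $k$.

### A.1. Positivity of the Multipliers

Put $\rho=mr$.

**Lemma 4.** *Let $H$ be a blow-up with part map $\varphi$, and let $R\subset V(H)$. Suppose $H[R]$ is the blow-up with a part map $\psi$ that takes each value at least $\rho$ times. Then $\varphi=\alpha\circ\psi$ on $R$ for some $\alpha\in\operatorname{Aut}(B)$.*

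*Proof.* For each $i$, choose $r$ representatives in $\psi^{-1}(i)$ that have a common value $\alpha(i)$ of $\varphi$. Then $S\in B$ if and only if $\alpha(S)\in B$, for every $r$-multiset $S$. Since $B$ is reduced, $\alpha$ is injective, and hence an automorphism.

Let $v\in R$, and let $S$ be an $(r-1)$-multiset. Realizing $S$ by representatives other than $v$, we see that $S+\psi(v)\in B$ if and only if $S+\alpha^{-1}(\varphi(v))\in B$. Since $B$ is reduced, $\psi(v)=\alpha^{-1}(\varphi(v))$. ∎

Fix a sequence of $m\rho$ labels in which each element of $[m]$ occurs $\rho$ times. A *frame* is a tuple of $m\rho$ vertices that induces the blow-up with these labels.

A frame $R$ *votes* $i$ for a vertex $v\notin R$ if $R+v$ induces the blow-up in which $v$ has label $i$. There is at most one such $i$, because $B$ is reduced. By Lemma 4, there is one whenever $R+v$ induces a blow-up.

**Lemma 5.** *There are $c,\delta_0>0$ with the following property for large $n$. Let $G\in\mathcal G_n$, and let $G'$ be a blow-up nearest to $G$. If $d\le\delta_0$ and $G'$ is $\delta_0$-balanced, then $f(G')-f(G)\ge cd$.*

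*Proof.* Fix $k\ge m\rho+r$, not smaller than the order of $f$. We first show that $d=O(u_k(G))$.

For small $\delta_0$, the graph $G$ has $\Omega(n^{m\rho})$ frames. Each frame $R$ defines a blow-up $G_R$: use the labels on $R$, the votes elsewhere, and the label 1 where there is no vote. By Lemma 4, an $r$-set $e$ has the same status in $G$ and $G_R$ whenever $G[R\cup e]$ is a blow-up.

There are $O(u_k(G)\,n^{m\rho+r})$ pairs $(R,e)$ for which $G[R\cup e]$ is not a blow-up. Averaging over $R$ gives $d=\operatorname{dist}(G)=O(u_k(G))$.

Next, fix a small $\theta>0$ and put $n'=\lfloor(1-\theta)n\rfloor$. An extremal graph on $n'$ vertices is an $o(1)$-balanced blow-up. The maximizers form one orbit, so after applying an automorphism we may assume that its part sizes $n'_i$ satisfy
$$
(1-2\theta)|V_i|\le n'_i\le|V_i|.
$$
Here $V_i$ are the parts of $G'$, and $\delta_0$ is taken small in terms of $\theta$.

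Let $A$ be the union of uniformly random $n'_i$-subsets of the parts $V_i$. Then $G'[A]$ is extremal, so perfect stability gives
$$
f(G'[A])-f(G[A])\ge c_1u_k(G[A])
$$
with $c_1>0$ independent of $\theta$.

Now take expectations. The weight of each $k$-set changes by a factor $1+O(\theta)$, and only $k$-sets containing a wrong set contribute to the left side. Therefore
$$
f(G')-f(G)+O(\theta d)\ \ge\ \tfrac12c_1u_k(G)\ \ge\ c_2d ,
$$
with $c_2>0$ independent of $\theta$. Choosing $\theta$ small completes the proof. ∎

### A.2. Squares along the Face

Let $R=(R_1,\dots,R_{2r+3})$ consist of $2r+3$ groups, each carrying the labels of a frame. Let $\iota(R)$ be the indicator that the whole tuple induces the blow-up with these labels. By Lemma 4,
$$
\mu:=\hat\iota=|\operatorname{Aut}(B)|\,(x_1\cdots x_m)^{(2r+3)\rho}.
$$
We have $0\le\mu\le1$ on $\Delta$, and $\mu$ takes the same value $\mu_0>0$ at all maximizers.

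When $\iota(R)=1$, let $c(R,v)$ be the label that receives at least $r+2$ of the groups' votes for $v$. If there is no such label, put $c(R,v)=1$.

Every polynomial on $\Delta$ is the expectation of a function of finitely many independent labels of law $x$. Substituting the labels $c(R,\cdot)$ *lifts* the polynomial to a function of $R$ and further vertices. A monomial lifts to an indicator function.

**Lemma 6.** *If $P\in T$, there is a sum of squares $s$ with $\hat s=P$ and with the following property. Whenever $G$ is admissible and $G'$ is a $\delta$-balanced blow-up on the same $n$ vertices, with $n$ large,*
$$
|s(G)-s(G')|\le C\,d\,(\delta+d+1/n). \tag{4}
$$

*Proof.* **Step 1: a polynomial identity.** The polynomial $z=1-\mu/\mu_0$ vanishes at the zeros of $P$. By (P2), $Pt_2=z^{2j}+t_1$ with $t_1,t_2\in T$. By (P1), $C_1-t_2\in T$ for a large constant $C_1$. Hence
$$
C_1P-z^{2j}=(C_1-t_2)P+t_1\in T .
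$$

Put $g=z^j(1-\mu)^{j'}$, regarded as a polynomial in $\mu$. It equals $1$ at $\mu=0$ and has negative derivative there. For large $j'$, we have $|g|<1$ when $0<\mu\le1$. Thus $1-g^2=\mu\kappa$ for a polynomial $\kappa$ that is positive on $\Delta$. By (P1), $\kappa-\varepsilon C_1\in T$ for some $\varepsilon>0$.

The polynomial $1-(1-\mu)^{2j'}$ comes from a nonnegative statistic, so it lies in $T$. Hence $z^{2j}-g^2\in T$. It follows that
$$
\sigma:=\kappa P-\varepsilon g^2=(\kappa-\varepsilon C_1)P+\varepsilon(C_1P-z^{2j})+\varepsilon(z^{2j}-g^2)\in T .
$$
The polynomial $\sigma$ is invariant under $\operatorname{Aut}(B)$, it vanishes at the maximizers, and
$$
P=\mu\sigma+g^2(P+\varepsilon\mu). \tag{5}
$$

**Step 2: lifting.** Write $\sigma$ as a sum of terms $x^\beta q(x)^2$. Each $q$ vanishes at the maximizers, because their coordinates are positive. Let $s_1$ be the sum of the squares
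$$
\iota(R)\,w(R,Y)\,q(R,U)\,q(R,U'),
$$
where $w$ is the lift of $x^\beta$ and $q$ now also denotes the lift of $q$. On a blow-up, the labels $c(R,\cdot)$ are the true ones up to an automorphism. Hence $\hat s_1=\mu\sigma$.

The polynomial $P+\varepsilon\mu$ is positive on $\Delta$. So the statistic $\lambda^*-f+\varepsilon\iota$ is positive on all blow-ups of some large fixed order. Let $w_0$ agree with it on those graphs and vanish on the other graphs of that order. Then $w_0\ge0$ and $\hat w_0=P+\varepsilon\mu$.

Let $s_2=w_0\cdot g(\iota)\cdot g(\iota)$, which is a square. Put $s=s_1+s_2$. By (5), $\hat s=P$.

**Step 3: the estimate for $s_1$.** Call $R$ *regular* if $\iota(R)=1$ in $G$ and $R$ does not contain two disjoint wrong sets. Tuples with $\iota(R)=1$ that are not regular contribute $O(d^2)$ to $s_1(G)$.

For regular $R$, at least $r+3$ groups have a union that contains no wrong set. To see this, take all groups if $R$ contains no wrong set, and otherwise take the groups that avoid one fixed wrong set in $R$. Call these groups *clean*.

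By Lemma 4, composing the part map of $G'$ with an automorphism gives a map $\bar c_R$ that agrees with the labels of the clean groups. Let $\bar w$ and $\bar q$ be the lifts formed with $\bar c_R$ in place of $c(R,\cdot)$. We use two observations.

(i) Given the other sampled vertices, the mean of $\bar q(R,U)$ over $U$ is $O(\delta+1/n)$, because $q$ vanishes at the maximizers.

(ii) If $c(R,v)\ne\bar c_R(v)$, then at most $r+1$ groups vote $\bar c_R(v)$. So there are at least two clean groups $R_a$ such that $R_a+v$ contains a wrong set.

Write $q'$ and $\bar q'$ for the values on $U'$. Then
$$
wqq'-\bar w\bar q\bar q'=(w-\bar w)\bar q\bar q'+w(q-\bar q)\bar q'+w\bar q(q'-\bar q')+w(q-\bar q)(q'-\bar q').
$$
By (ii), each of the first three terms vanishes outside an event of probability $O(d)$. That event does not involve the tuple of one of the factors $\bar q,\bar q'$. By (i), these terms have mean $O(d(\delta+1/n))$.

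If the last term is nonzero, then both $U$ and $U'$ contain a mislabelled vertex. By (ii), we may choose different clean groups for these two vertices, which produces two disjoint wrong sets. So the last term has mean $O(d^2)$.

It remains to compare the mean of $\mathbf 1_{\{R\text{ regular}\}}\bar w\bar q\bar q'$ with the value of the square on $G'$. The integrands coincide when $R$ contains no wrong set. The other tuples $R$ have probability $O(d)$, and by (i) they contribute $O(d(\delta+1/n))$ to each mean. This proves (4) for $s_1$.

**Step 4: the estimate for $s_2$.** Use the same expansion with $w=w_0$ and $q=g(\iota)$, where the bars now denote values in $G'$. Observation (i) holds because $g$ vanishes at $\mu_0$. A factor differs from its barred version only if its own tuple contains a wrong set. The same bounds follow. ∎

### A.3. Proof of Theorem 3

The last assertion follows from (P3), and (b) clearly implies (a).

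Assume (a). Evaluating certificates on blow-up models shows that for every $\varepsilon>0$, the polynomial $P+\varepsilon$ is a sum of terms $x^\beta q^2$ of degree at most $N$. Integration over $\Delta$ bounds the Gram matrices of these terms. Passing to a limit gives (c).

Now assume (c), and take $s$ from Lemma 6. Put $h_0=\lambda^*-f-s$, and regard it as a statistic of some order $k$. Write $u=u_k$.

As a homogeneous polynomial of degree $k$, $\hat h_0$ is zero. Its coefficients are positive multiples of the values of $h_0$ on the $k$-vertex blow-ups, so all these values vanish. Hence, for some $C_0\ge1$,
$$
|h_0(G)|\le C_0\,u(G)\qquad\text{for all admissible $G$ with at least $k$ vertices}. \tag{6}
$$

**The region near the optimum.** There are $\eta\in(0,1)$ and $c>0$ such that, for large $n$ and $G\in\mathcal G_n$,
$$
\lambda^*-f(G)\le\eta\quad\Longrightarrow\quad h_0(G)\ge c\operatorname{dist}(G). \tag{7}
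$$
Indeed, let $G'$ be a nearest blow-up. Perfect stability gives $d=O(\eta)+o(1)$. Then $\lambda^*-f(G')=O(\eta)+o(1)$, so $G'$ is $\delta$-balanced, with $\delta$ as small as we wish when $\eta$ is small. Since $h_0(G')=0$,
$$
h_0(G)=\big(f(G')-f(G)\big)-\big(s(G)-s(G')\big).
$$
Lemma 5 and (4) now give (7).

**The cut.** Put $u_0=\eta/(32C_0)$. Choose an integer $\ell$ such that
$$
\ell\ge8C_0/\eta\qquad\text{and}\qquad\|s\|_\infty(1-u_0)^\ell\le\eta/2 .
$$
Let $\Pi=(1-u)^\ell$. This statistic is the indicator that $\ell$ disjoint $k$-tuples all induce blow-ups, so $s\Pi$ is a sum of squares. We claim that
$$
h:=\lambda^*-f-s\Pi=h_0+s(1-\Pi)
$$
is nonnegative on $\mathcal G_n$ for large $n$. This gives (b), with $N=n$.

Write $\vartheta=1-\Pi(G)$, so that $\vartheta\le\ell u(G)$. Deleting $k\ell$ vertices changes $s(G)$ by $O(1/n)$. Therefore
$$
h(G)=h_0(G)+\big(s(G)+O(1/n)\big)\vartheta, \tag{8}
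$$
where the implied constant may depend on $\ell$. There are three cases.

*Case 1: $\lambda^*-f(G)\le\eta$.* We have $s(G)\ge-O(1/n)$ and $\vartheta=O(\operatorname{dist}(G))$. By (7) and (8),
$$
h(G)\ge\big(c-O(1/n)\big)\operatorname{dist}(G)\ge0 .
$$

*Case 2: $\lambda^*-f(G)>\eta$ and $u:=u(G)\le u_0$.* By (6), $s(G)\ge\eta-C_0u\ge\eta/2$. If $u=0$, then $h(G)=0$, so assume $u>0$.

For large $n$, two given $k$-tuples both fail to induce blow-ups with probability at most $2u^2$. Bonferroni's inequality, applied to $\ell'=\min\{\ell,\lfloor1/(2u)\rfloor\}$ of the tuples, gives
$$
\vartheta\ge\ell'u(1-\ell'u)\ge\min\{\ell u/2,\ 1/8\}.
$$
By (6) and (8),
$$
h(G)\ge-C_0u+\tfrac{\eta}{4}\vartheta\ge-C_0u+\min\{C_0u,\ \eta/32\}=0 .
$$

*Case 3: $\lambda^*-f(G)>\eta$ and $u(G)>u_0$.* Here $\Pi(G)\le(1-u_0)^\ell+o(1)$. Hence
$$
h(G)\ge\eta-\|s\|_\infty\Pi(G)\ge\eta/2-o(1)>0 .
$$

This proves the claim and the theorem. ∎
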